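\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{PR}{Pugh--Robinson Theorem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\par\vspace{5pt}\noindent{\sl #1:\/}}

\title{A closing lemma beyond $C^1$ for conservative maps and flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Periodic points are known to be dense for a $C^1$-generic conservative diffeomorphism. We show that this remains true above $C^1$. Let $M$ be a closed manifold of dimension $d\geq 3$ with a volume form or a symplectic form, and let $0<\alpha\leq(20d)^{-3}$. Then the Closing Lemma and the General Density Theorem hold for the $C^{1+\alpha}$-topology, in the closure of the space of conservative $C^2$-diffeomorphisms. No hypothesis is made on the dynamics. We also prove the corresponding Closing Lemmas for Hamiltonian, Reeb and non-singular incompressible flows. The proof is probabilistic.
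\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background.}
In 1892 Poincar\'e~\cite{Poincare} suggested that the motions of a conservative system can be approximated by periodic ones. The modern form of this suggestion is the {\it closing problem\/}: can a periodic orbit through a given open set be created by a $C^r$-small perturbation? For $r=1$ and open sets containing a non-wandering point, Pugh~\cite{Pugh} showed in 1967 that it can. The conservative case followed in 1983~\cite{PR}.

\begin{PR}
Periodic points are dense for a $C^1$-generic volume-preserving or symplectic diffeomorphism of a closed manifold.
\end{PR}

The closing problem in higher regularity is the tenth on Smale's list~\cite{Smale}; see~\cite{AZ,IrieSurvey} for surveys. For conservative systems in low dimensions it has been solved using Floer theory. Irie~\cite{Irie} proved the $C^\infty$-Closing Lemma for Reeb flows in dimension three. For area-preserving maps of surfaces it is due to Asaoka and Irie~\cite{AI} in the Hamiltonian case, and to Cristofaro-Gardiner, Prasad and Zhang~\cite{CPZ} and Edtmair and Hutchings~\cite{EH} in general.

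In higher dimensions the known results with $r>1$ need special structure. They cover certain partially hyperbolic maps~\cite{XZ,GS}, pseudo-rotations~\cite{CS}, neighbourhoods of certain invariant Lagrangians~\cite{CST}, and nearly integrable systems~\cite{Xue}. Moreover, Herman~\cite{Herman} showed that the Closing Lemma for Hamiltonian flows is false when $r$ is large compared with the dimension. To our knowledge, for general conservative diffeomorphisms in dimension three or greater, no $C^r$-Closing Lemma was known for any real $r>1$.

De Faria, Hazard and Tresser~\cite{FHT} used H\"older and Sobolev classes to study how generic dynamics changes between $C^0$ and $C^1$. They proved Closing Lemmas in these classes, and asked whether such lemmas could yield a new proof of Pugh's. As they point out, scaling works in one's favour below $C^1$. Indeed, a $C^r$-small perturbation supported in a ball of radius $\delta$ can move points by $o(\delta^r)$. For $r<1$ a single perturbation therefore crosses the ball, and for $r=1$ a bounded number of them do. For $r>1$ the number required is a power of $1/\delta$. This is far longer than the time for which a ball of radius $\delta$ evolves linearly, and the classical arguments break down. In this paper we carry the H\"older scale past this point.

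\subsection{Summary of results.}
For $d\geq 3$ set
\[
\alpha_d=(20d)^{-3} .
\]
Manifolds and differential forms are of class $C^\infty$.

\begin{maintheorem}[$C^{1+\alpha}$-Closing Lemma]\label{thm:A}
Let $M$ be a closed manifold of dimension $d\geq3$, let $\omega$ be a volume form or a symplectic form on $M$, and let $0<\alpha\leq\alpha_d$. Let $f$ be a $C^2$-diffeomorphism preserving $\omega$ and let $U\subset M$ be a non-empty open set. Then there are $C^\infty$-diffeomorphisms $h$ preserving $\omega$, arbitrarily $C^{1+\alpha}$-close to the identity, such that $h\circ f$ has a periodic point in $U$. In the symplectic case $h$ can be taken Hamiltonian.
\end{maintheorem}

As in~\cite{FHT}, genericity is considered in the closure of a smoother class. Denote by $\mathcal{D}^{1+\alpha}_\omega(M)$ the closure, in the space of $C^{1+\alpha}$-diffeomorphisms, of the set of $C^2$-diffeomorphisms preserving $\omega$. This is a Baire space.

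\begin{maintheorem}[$C^{1+\alpha}$-General Density Theorem]\label{thm:B}
Let $M$, $\omega$ and $\alpha$ be as in Theorem~\ref{thm:A}.
\begin{itemize}
\item[(a)] For every $x\in M$, the maps for which $x$ is periodic are dense in $\mathcal{D}^{1+\alpha}_\omega(M)$.
\item[(b)] For a generic map in $\mathcal{D}^{1+\alpha}_\omega(M)$, periodic points are dense in $M$.
\end{itemize}
\end{maintheorem}

The same method applies to flows.

\begin{maintheorem}[Closing Lemma for Flows]\label{thm:C}
Let $X$ be a nowhere vanishing $C^\infty$ vector field on a closed manifold $Y$ of dimension $d+1\geq4$. Let $U\subset Y$ be a non-empty open set and let $0<\alpha\leq\alpha_d$.
\begin{itemize}
\item[(a)] If $X$ is divergence-free, then a periodic orbit meeting $U$ can be created by an arbitrarily $C^{1+\alpha}$-small divergence-free perturbation of $X$.
\item[(b)] If $Y$ is a regular level of a smooth function $H$ on a symplectic manifold and $X$ is its Hamiltonian vector field, then the same can be done by an arbitrarily $C^{2+\alpha}$-small perturbation of $H$.
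\item[(c)] If $X$ is the Reeb vector field of a contact form $\lambda$, then the same can be done by an arbitrarily $C^{2+\alpha}$-small perturbation of the one-form $\lambda$.
\end{itemize}
Moreover, on a closed symplectic manifold $M$ of dimension $d+2\geq6$, periodic orbits are dense for a generic Hamiltonian in the $C^{2+\alpha}$-closure of $C^\infty(M)$.
\end{maintheorem}

By Herman's example, some upper bound on the regularity is necessary in~(b). We have not tried to optimise $\alpha_d$. Invariance of volume is used throughout, and we prove nothing about the dissipative closing problem.

The idea of the proof is as follows. Suppose that no orbit can be closed. We first show that orbits with added noise rarely come back close to themselves within a time which is a small negative power of the noise level. During that time the noise can therefore be produced by a single random diffeomorphism. Next, an entropy estimate shows that $n$ steps of noise of size $\sigma$ erase a displacement of size nearly $\sigma\sqrt n$, whatever the map may be. So a gap of that size can be bridged by $n$ tiny perturbations. These must not disturb the rest of the orbit, which may be very long. Their supports have total volume about $n\sigma^d$, whereas a ball of the size of the gap has volume about $n^{d/2}\sigma^d$. For $d\geq3$ the ball is much larger, and an argument of Kac type shows that the orbit can reach the ball without meeting the supports.

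Spreading a jump over many iterates is Pugh's idea, and the use of an invariant measure to select a good return goes back to Ma\~n\'e~\cite{Mane}. The entropy estimate (Lemma~\ref{lem:forget}) adapts a standard argument from the theory of random walks~\cite{KV,BDKY}.

\subsection{Structure of the paper.}
In Part~I we prove a Closing Lemma for piecewise smooth maps of the torus. After the preliminary Section~\ref{sec:prelim}, short returns are treated in Section~\ref{sec:short}. The random perturbation is defined in Section~\ref{sec:random}, bridges are built in Section~\ref{sec:bridges}, and the orbit is closed in Section~\ref{sec:closing}. In Part~II we deduce Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C}. Section~\ref{sec:open} lists open problems. The elementary perturbation used throughout is constructed in Appendix~\ref{app:moves}.

\subsection{Notation and terminology.}
We write $|\cdot|$ and $|\cdot|_\infty$ for the Euclidean and maximum norms, and also for the associated distances on $\T=\mathbb{R}^d/\mathbb{Z}^d$. Lebesgue measure on $\T$ is denoted by $\mu$. Cubes have sides parallel to the axes. If $Q$ is a cube of side $a$, its {\it $\kappa$-core\/} $Q^\kappa$ is the set of points of $Q$ at distance at least $\kappa a$ from $\partial Q$. A {\it $\delta$-pseudo-orbit\/} of $f$ is a sequence with $|f(y_t)-y_{t+1}|\leq\delta$. The letter $C$ denotes constants which may change from line to line but do not depend on the large parameters $A$ and $K$ introduced below.

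\section{Part I -- Piecewise Smooth Maps}

\subsection{Preliminaries.}\label{sec:prelim}
Fix $d\geq3$ and $0<\alpha\leq\alpha_d$.

\subsubsection*{Admissible maps.}
Let $\Sigma\subset\T$ be closed. An injective $C^2$-map $f\colon\T\setminus\Sigma\to\T$ is {\it admissible\/} if $|\det Df|=1$ and, for some $L\geq1$,
\[
\|Df\|\leq L,\qquad \|D^2f\|\leq L,\qquad
\mu\{x:\dist(x,\Sigma)\leq\delta\}\leq L\delta\quad\text{for all }\delta>0 .
\]
Up to null sets, such a map is a $\mu$-preserving bijection. Periodic orbits are always understood to be disjoint from $\Sigma$.

\subsubsection*{Moves and layers.}
Let $Q$ be a cube of side $a<1$, let $0<\kappa\leq\frac14$, and let $\theta$ be a vector with $|\theta|\leq\kappa a/2$. In Appendix~\ref{app:moves} we construct a smooth volume-preserving diffeomorphism, supported in the interior of $Q$, which equals $x\mapsto x+\theta$ on $Q^\kappa$. We call it a {\it move\/}. The construction commutes with translations of $Q$. For even $d$ it has a Hamiltonian version, and we fix one version throughout. The {\it size\/} of the move is
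\begin{equation}\label{eq:size}
\frac{|\theta|}{\kappa^2a}\,(\kappa a)^{-\alpha} .
\end{equation}
When $\kappa$ is not specified it equals $\frac14$. A {\it layer\/} is a product of finitely many moves (possibly none) whose closed cubes have disjoint interiors and do not meet $\Sigma$. Its size is the largest size of its moves. By Lemma~\ref{lem:move}, layers of small size are $C^{1+\alpha}$-close to the identity.

\begin{theorem}[Closing Lemma for Admissible Maps]\label{thm:model}
Let $f$ be admissible, let $U\subset\T$ be non-empty and open, and let $\gamma>0$. There are layers $h_1,h_2,h_3$ of size at most $\gamma$ such that $h_1\circ h_2\circ h_3\circ f$ has a periodic point in $U$.
\end{theorem}

The proof occupies the rest of Part~I. We fix $f$, $U$ and $\gamma$, and make the following assumption, which will lead to a contradiction.
\begin{equation}\label{H}
\text{The conclusion of Theorem~\ref{thm:model} fails.}\tag{H}
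\end{equation}
We also fix open cubes $U_1\Subset U_2\Subset U\setminus\Sigma$.

\subsection{Short returns.}\label{sec:short}
In this section $A$ is a sufficiently large integer, and
\[
\Omega=A^{6d},\qquad \Lambda=2(LA^5)^d .
\]
Since $d\geq3$, we have $A^2\Lambda\leq C\Omega/A$. Call a finite or infinite sequence $(p_t)_{t\geq0}$ {\it tame\/} if $\dist(p_t,\Sigma)\geq A^{-3}$ for all $t$, and the products
\[
\Pi_{u,t}=Df(p_{t-1})\cdots Df(p_u)
\]
have norm at most $\Lambda$ whenever $0\leq t-u\leq A^2$.

\begin{lemma}\label{lem:tame}
Let $(p_t)$ be tame and let $\delta\leq\Omega^{-4}$. Let $(y_t)$ and $(z_t)$ be $\delta$-pseudo-orbits such that $|y_t-p_t|\leq\Omega^{-2}$ for all $t$ and $|z_0-y_0|\leq\delta$. Then
\[
|z_t-y_t|\leq\Omega\delta\qquad\text{for }t\leq A^2 .
\]
If $(y_t)=(p_t)$, then also $\|Df(z_{t-1})\cdots Df(z_u)-\Pi_{u,t}\|\leq\Omega^3\delta$ for $u\leq t\leq A^2$.
\end{lemma}

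\begin{proof}
Take matrices $M_j$ with $\|M_j-Df(p_j)\|\leq\lambda\leq\Omega^{-1}$, and let $M_{u,t}=M_{t-1}\cdots M_u$. The identity
\[
M_{u,t}-\Pi_{u,t}=\sum_{u\leq j<t}\Pi_{j+1,t}\,(M_j-Df(p_j))\,M_{u,j}
\]
and induction on $t$ give, for $t-u\leq A^2$,
\begin{equation}\label{eq:products}
\|M_{u,t}-\Pi_{u,t}\|\leq2A^2\Lambda^2\lambda,\qquad \|M_{u,t}\|\leq2\Lambda .
\end{equation}
Suppose that $|z_j-y_j|\leq\Omega\delta$ for $j<t$. Then $z_{j+1}-y_{j+1}=M_j(z_j-y_j)+e_j$, where $|e_j|\leq2\delta$ and $M_j$ is the mean of $Df$ on the segment $[y_j,z_j]$. As $\|M_j-Df(p_j)\|\leq2L\Omega^{-2}$, we obtain $|z_t-y_t|\leq2\Lambda(1+2A^2)\delta\leq\Omega\delta$. This proves the first claim. The second is~\eqref{eq:products} with $M_j=Df(z_j)$ and $\lambda=L\Omega\delta$.
\end{proof}

A tame loop can be closed. If two of its points are too close to be perturbed separately, we average the loop with its time shifts, which lowers the period.

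\begin{lemma}\label{lem:average}
Let $(p_t)$ be a tame $\Omega^{-5}$-pseudo-orbit of period $k\leq A$. There is a layer $h$ of size at most $\gamma$ such that $h\circ f$ has a periodic orbit $(y_t)$ with $|y_t-p_t|\leq\Omega^{-2}$ for all $t$.
\end{lemma}

\begin{proof}
Let $q\geq1$ be the least integer for which some $q$-periodic sequence $(y_t)$ satisfies, for all $t$,
\begin{equation}\label{eq:class}
|y_t-p_t|\leq(k-q)A\Omega^{-3},\qquad |f(y_t)-y_{t+1}|\leq(k-q+1)\Omega^{-5} .
\end{equation}
The sequence $(p_t)$ shows that $q\leq k$. In particular $|y_t-p_t|\leq\Omega^{-2}$, and $(y_t)$ is an $\Omega^{-4}$-pseudo-orbit.

Suppose that $|y_i-y_{i+l}|\leq\Omega^{-4}$ for some $i$ and some $0<l<q$. Apply Lemma~\ref{lem:tame}, starting at time $i$, with $z_t=y_{t+l}$. By periodicity we get $|y_{t+l}-y_t|\leq\Omega^{-3}$ for all $t$. So the points $y_{t+jl}$, $0\leq j<q$, lie within $A\Omega^{-3}$ of $y_t$. Let $y'_t$ be their barycentre. The sequence $(y'_t)$ is $l$-periodic and $|y'_t-y_t|\leq A\Omega^{-3}$. By Taylor's formula, $f(y'_t)$ differs from the barycentre of the points $f(y_{t+jl})$ by at most $L(2A\Omega^{-3})^2\leq\Omega^{-5}$. Hence $(y'_t)$ satisfies~\eqref{eq:class} with $l$ in place of $q$, contradicting minimality.

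It follows that the cubes of side $\Omega^{-4}/\sqrt d$ centred at $y_1,\ldots,y_q$ are disjoint. In the cube about $y_t$ take the move sending $f(y_{t-1})$ to $y_t$. The resulting layer has size at most $CA\Omega^{4\alpha-1}\leq\gamma$.
\end{proof}

\begin{proposition}[Short Returns are Rare]\label{prop:short}
Assume~\eqref{H} and let $0<\epsilon\leq\Omega^{-7}$. Let $w_1,w_2,\ldots$ be independent, identically distributed random vectors with $|w_t|\leq\epsilon$ and with density at most $A\epsilon^{-d}$. Let $Y_0$ be uniform on $\T$ and independent of them, and let $Y_{t+1}=f(Y_t)+w_{t+1}$. Then
\[
\PP\bigl(Y_0\in U_2\text{ and }|Y_i-Y_j|\leq\epsilon\text{ for some }0\leq i<j\leq A\bigr)\leq C/A .
\]
\end{proposition}

\begin{proof}
The chain is stationary, and its transitions do not increase the supremum of a density. We discard several events of probability at most $C/A$ and show that nothing remains.

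\step{Setup}
Call $x$ {\it regular\/} if $\dist(f^t(x),\Sigma)\geq A^{-3}$ for $0\leq t\leq A$. Outside an event of probability $C/A$, the points $Y_0,\ldots,Y_A$ are regular. Next, the events
\[
\{Y_{jA}\in U_2,\text{ and }Y_{j'A}\notin U_2\text{ for }j<j'\leq j+A\},\qquad 0\leq j\leq A ,
\]
are disjoint and equally likely. Discarding the first, we may assume that
\begin{equation}\label{eq:recur}
Y_t\in U_2\quad\text{for some }A\leq t\leq A^2 .
\end{equation}

\step{Returns with large derivative}
Let $x$ be regular and let $1\leq k\leq A$. Suppose that $\|Df^t(x)\|>A^5$ for some $t\leq k$, and take the least such $t$, so that $t\geq2$. We claim that
\begin{equation}\label{eq:large}
\PP\bigl(|Y_k-x|\leq\epsilon\mid Y_0=x\bigr)\leq CA^{-3} .
\end{equation}
A matrix with determinant $\pm1$ satisfies $\|P^{-1}\|\leq\|P\|^{d-1}$. Hence the orbit $x,\ldots,f^t(x)$ is tame. Fix $w_2,\ldots,w_{t-1}$ and regard $f(Y_{t-1})$ as a function $\Phi(w_1)$ on the ball $|w_1|\leq\epsilon$. By Lemma~\ref{lem:tame}, $D\Phi$ is everywhere within $1$ of $\Pi_{1,t}$, and $\|\Pi_{1,t}\|>A^5/L$. So there are unit vectors $e,e'$ with $\langle e',D\Phi\,e\rangle\geq A^5/2L$ on the whole ball. For each $y$, the set $\{|\Phi-y|\leq\epsilon\}$ therefore meets every line parallel to $e$ in length at most $C\epsilon A^{-5}$. Thus it has probability at most $CA^{-4}$. It follows that $Y_t=\Phi(w_1)+w_t$ has density at most $CA^{-3}\epsilon^{-d}$. The same then holds for $Y_k$, which gives~\eqref{eq:large}.

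Let $E_k$ be the set of regular points $x$ such that
\[
\|Df^t(x)\|\leq A^5\ \text{ for all }t\leq k,\qquad |f^k(x)-x|\leq2\Omega\epsilon .
\]
Sum~\eqref{eq:large} over the pairs $i<j$, and use Lemma~\ref{lem:tame} when the derivative is not large. We find that, outside an event of probability $C/A$, the inequality $|Y_i-Y_j|\leq\epsilon$ implies $Y_i\in E_{j-i}$.

\step{Returns with derivative far from the identity}
Let $E'_k$ be the set of $x\in E_k$ with $\|Df^k(x)-I\|>A^{-3}$. For such $x$, Lemma~\ref{lem:tame} gives $\|Df^k-Df^k(x)\|\leq\Omega^{-1}$ on the ball of radius $\Omega^{-4}$ about $x$. Apply the argument with parallel lines to $f^k-\mathrm{id}$. It shows that $E_k$ fills a proportion at most $CA^3\Omega^5\epsilon\leq C/\Omega$ of this ball. Covering $E'_k$ by the balls centred at a maximal $\Omega^{-4}$-separated subset of $E'_k$, we get $\mu(E'_k)\leq C/\Omega$. So we may also discard the event that $Y_i\in E'_k$ for some $i,k\leq A$.

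\step{The remaining returns}
We are left with the case $x=Y_i\in E_k\setminus E'_k$, where $i,k\leq A$. The periodic sequence $p_t=f^{\,t\bmod k}(x)$ is an $\Omega^{-5}$-pseudo-orbit. For $t-u\leq A^2$ we have
\[
\Pi_{u,t}=Df^{t'}(x)\,\bigl(Df^k(x)\bigr)^j\,\bigl(Df^{u'}(x)\bigr)^{-1}
\]
with $0\leq u',t'<k$ and $0\leq j\leq A^2$. Its norm is at most $A^{5d}(1+A^{-3})^{A^2}\leq\Lambda$. Thus $(p_t)$ is tame, and by Lemma~\ref{lem:tame} we have $|Y_{i+t}-p_t|\leq\Omega^{-4}$ for $t\leq A^2$. By~\eqref{eq:recur}, some $p_t$ lies within $\Omega^{-4}$ of $U_2$. The periodic orbit given by Lemma~\ref{lem:average} then meets $U$, contrary to~\eqref{H}.
\end{proof}

The smoothness of $f$ will not be used again in Part~I.

\subsection{The random perturbation.}\label{sec:random}
Let $K$ be a sufficiently large integer. We set
\[
n=K^{32d-1},\qquad N=K^{32d},\qquad \eta=K^{-35d},
\]
and we use the following lengths, listed in decreasing order:
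\[
\ell=K^{-3600d^3},\qquad R=\eta^2\ell,\qquad r=K^{-2}R,\qquad \rho=K^{-5}R,\qquad \sigma=K^{-40}R .
\]
Since $\sigma\geq K^{-4000d^3}$ and $\alpha\leq1/(8000d^3)$,
\begin{equation}\label{eq:alpha}
\sigma^{-\alpha}\leq K^{1/2} .
\end{equation}

\step{Construction of the perturbation}
Partition $\T$ into half-open cubes of side $\ell$, called {\it blocks\/}. A block is {\it active\/} if its closure does not meet $\Sigma$. Let $V$ be the union of the blocks contained in $U_1$. These are active, and $\mu(V)\geq1/C$. We make the following random choices, all uniform and independent.
\begin{itemize}
\item[(1)] For each block $B$ choose an offset $o_B\in[0,R)^d$. The cubical grids with vertex sets $o_B+R\mathbb{Z}^d$ and $o_B+r\mathbb{Z}^d$ cut $B$ into {\it large cells\/} and {\it small cells\/} respectively. Each small cell lies in a large one. A cell is {\it full\/} if it is a whole cube of its grid.
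\item[(2)] For each full small cell $c$ in an active block choose $\theta_c\in[-\rho,\rho]^d$. Let $\phi$ be the layer consisting of the moves by $\theta_c$ in these cells, with $\kappa=1/K$.
\item[(3)] For each active block $B$ choose $\zeta_B\in[-\sigma,\sigma]^d$. Let $\psi$ be the layer consisting of the moves by $\zeta_B$ in these blocks, with $\kappa=\eta$.
\end{itemize}
Define
\[
g=\psi\circ f\circ\phi,\qquad x_t=g^t(x) .
\]
For every choice of the parameters, $g$ is a $\mu$-preserving bijection up to null sets.

\step{Size of the perturbation}
By~\eqref{eq:size} and~\eqref{eq:alpha}, both $\phi$ and $\psi$ have size at most $CK^{-1/2}\leq\gamma$. The map $\phi$ preserves $V$ and conjugates $h\circ g$ to $\phi\circ h\circ\psi\circ f$. Hence~\eqref{H} implies:
\begin{equation}\label{H'}
\text{If $h$ is a layer of size at most $\gamma$, then $h\circ g$ has no periodic point in $V$.}\tag{H$'$}
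\end{equation}

\step{Comparison with a Markov chain}
A point is {\it deep\/} if it lies in the core $B^{2\eta}$ of an active block $B$. The points which are not deep have measure at most $C\eta$. A finite sequence is {\it fresh\/} if its points are deep and lie in pairwise distinct blocks. For fixed $\phi$, consider the Markov chain
\begin{equation}\label{eq:chain}
X_{t+1}=f(\phi(X_t))+\zeta_{t+1} ,
\end{equation}
where $\zeta_1,\zeta_2,\ldots$ are uniform in $[-\sigma,\sigma]^d$ and independent of each other and of $\phi$.

\begin{lemma}\label{lem:fresh}
\begin{itemize}
\item[(a)] Fix $\phi$ and let $X_0=x$. The laws of $(x_0,\ldots,x_N)$ and $(X_0,\ldots,X_N)$ have the same restriction to the set of fresh sequences.
\item[(b)] Assume~\eqref{H}, and let $\phi$ be random. For every vector $v$ with $|v|\leq\ell$,
\[
\int_V\PP\bigl((X_0,\ldots,X_N)\text{ is not fresh}\mid X_0=x+v\bigr)\,d\mu(x)\leq CK^{-3d} .
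\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Suppose that a fresh sequence $u_0,\ldots,u_t$ has been produced, and let $B$ be the block containing $y=f(\phi(u_t))$. The next point is $\psi(y)$ in the first process and $y+\zeta_{t+1}$ in the second. In either process it can extend the fresh sequence only if $B$ is active, $B$ has not been visited, and $y\in B^\eta$. Here we use that $\psi$ preserves each block and that $\psi(B^\eta)=B^\eta+\zeta_B\supset B^{2\eta}$ for active $B$. When these conditions hold, $\psi(y)=y+\zeta_B$, and $\zeta_B$ is independent of the past. So the two transition laws agree.

(b) For a deep point $u$, the position of $u$ in its small cell is uniform, because of the random offset. Hence the law $\nu$ of $\phi(u)-u$ does not depend on $u$. It is supported in $[-r,r]^d$. The restrictions of $\phi$ to distinct blocks are independent. So, on fresh sequences, the law of $(X_t)$ agrees with that of the chain
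\[
\tilde X_{t+1}=f(\tilde X_t+\xi_t)+\zeta_{t+1} ,
\]
where the $\xi_t$ are independent with law $\nu$. Take $\tilde X_0$ uniform on $\T$. The probability that one of $\tilde X_0,\ldots,\tilde X_N$ is not deep is at most $CN\eta=CK^{-3d}$.

Put $Y_t=\tilde X_t+\xi_t$, so that $Y_{t+1}=f(Y_t)+w_{t+1}$ with $w_t=\zeta_t+\xi_t$. Let $A=K^{84d^2}\geq N$ and $\epsilon=\sqrt d\,\ell$. Then $|w_t|\leq\epsilon\leq K^{-3528d^3}=\Omega^{-7}$. The density of $w_t$ is at most
\[
(2\sigma)^{-d}\leq CK^{70d^2+40d}\,\epsilon^{-d}\leq A\epsilon^{-d} .
\]
If $\tilde X_0\in V+v$, then $Y_0\in U_2$. If $\tilde X_i$ and $\tilde X_j$ are deep points of the same block, then $|Y_i-Y_j|\leq\epsilon$. The claim now follows from Proposition~\ref{prop:short}.
\end{proof}

\subsection{Bridges.}\label{sec:bridges}
The chain~\eqref{eq:chain} forgets small changes of its initial point. Fix $\phi$, and for $k\geq1$ let $p^k_x$ be the density of $X_k$ when $X_0=x$.

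\begin{lemma}[Loss of Memory]\label{lem:forget}
Let $j$ be a positive integer and let $|v|_\infty\leq j\sigma$. Then
\[
\int_{\T}\|p^n_{x+v}-p^n_x\|_{L^1}\,d\mu(x)\leq Cj\sqrt{\frac{\log(1/\sigma)}{n}} ,
\]
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Let $I_k=\iint p^k_x(y)\log p^k_x(y)\,d\mu(y)\,d\mu(x)$. Since $p^k_x\leq\sigma^{-d}$, we have $0\leq I_k\leq d\log(1/\sigma)$. So there is $k$ with $1\leq k\leq n$ and $I_k-I_{k+1}\leq d\log(1/\sigma)/n$.

Let $\bar p_y=\EE\,p^k_{y+\zeta}$, with $\zeta$ uniform in $[-\sigma,\sigma]^d$. Then $p^{k+1}_x=\bar p_{f(\phi(x))}$. As $f\circ\phi$ and all translations preserve $\mu$,
\[
I_k-I_{k+1}=\int\EE\Bigl[\int p^k_{y+\zeta}\log\frac{p^k_{y+\zeta}}{\bar p_y}\,d\mu\Bigr]\,d\mu(y) .
\]
Pinsker's inequality states that $\|p-q\|_{L^1}^2\leq2\int p\log(p/q)$ for probability densities $p$ and $q$. Together with the Cauchy--Schwarz inequality, it gives
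\[
(2\sigma)^{-d}\iint_{|x-y|_\infty\leq\sigma}\|p^k_x-\bar p_y\|_{L^1}\,d\mu(x)\,d\mu(y)\leq\beta,
\qquad \beta=\sqrt{\frac{2d\log(1/\sigma)}{n}} .
\]
Let $|u|_\infty\leq\sigma$. The points $y$ within $\sigma$ of both $x$ and $x+u$ in the maximum norm have measure at least $\sigma^d$. Averaging the triangle inequality over these $y$ gives $\int\|p^k_{x+u}-p^k_x\|_{L^1}\,d\mu(x)\leq2^{d+1}\beta$. Apply this $j$ times with $u=v/j$, using the translation invariance of $\mu$. Finally, further steps of the chain do not increase $L^1$-distances, so $k$ may be replaced by $n$.
\end{proof}

Let $(u_0,\ldots,u_k)$ be a fresh sequence with $n\leq k\leq N$. A {\it $v$-bridge\/} for it is a fresh sequence $(z_0,\ldots,z_k)$ such that
\[
z_0=u_0+v,\qquad |z_{t+1}-f(\phi(z_t))|_\infty\leq\sigma\ \ (0\leq t<n),\qquad z_t=u_t\ \ (n\leq t\leq k) .
\]
This notion involves $\phi$ but not $\psi$. Since $z_{t+1}$ is deep, the point $f(\phi(z_t))$ lies in the $\eta$-core of the same block. Hence
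\begin{equation}\label{eq:bridge}
|z_{t+1}-g(z_t)|_\infty\leq2\sigma\qquad(0\leq t<n) .
\end{equation}

Let $\mathcal{N}=r\mathbb{Z}^d\cap[-R,R]^d$. This set has at most $CK^{2d}$ elements. From now on $\mathbf{P}$ denotes the completed product of $\mu|_V$, which governs the point $x$, with the law of the parameters of $g$. Its total mass is at most one. The existence of a bridge defines a projection of a Borel set, and so is a measurable condition.

\begin{proposition}\label{prop:bridges}
Assume~\eqref{H}. Outside a set of $\mathbf{P}$-measure $C/K$, the sequence $(x_0,\ldots,x_N)$ is fresh and has a $v$-bridge for every $v\in\mathcal{N}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:fresh}(a) we may replace $(x_t)$ by the chain $(X_t)$ started at $x$. Fix $v\in\mathcal{N}$ and let $(X'_t)$ be the chain started at $x+v$, with the same $\phi$. Given $x$ and $\phi$, the two chains can be coupled so that they coincide from time $n$ onwards, except with probability $\frac12\|p^n_{x+v}-p^n_x\|_{L^1}$. If they do coincide and both are fresh, then $(X'_t)$ is a $v$-bridge for $(X_t)$. We use Lemma~\ref{lem:fresh}(b), and Lemma~\ref{lem:forget} with $j=K^{40}$, and sum over $v$. The exceptional set has measure at most
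\[
CK^{2d}\Bigl(K^{-3d}+K^{40}\,K^{-16d+1/2}\sqrt{\log K}\Bigr) .
\]
As $d\geq3$, this is at most $C/K$.
\end{proof}

\subsection{Closing the orbit.}\label{sec:closing}
For $x\in V$ define the following times for the map $g$:
\begin{itemize}
\item $T(x)$, the first return time of $x$ to its large cell;
\item $\tau(x)$, the first return time of $x$ to its small cell;
\item $m(x)\geq n$, the time of the $n$th return of $x$ to $V$.
\end{itemize}
Recall that the first return map to a set preserves the restricted measure, and that the integral of the return time over the set is at most one~\cite{Kac}. Hence $x\mapsto x_{T(x)}$ and $x\mapsto x_{m(x)}$ preserve $\mu|_V$. Since there are at most $(2/r)^d$ small cells, we also have
\begin{equation}\label{eq:kac}
\int_V m\,d\mu\leq n,\qquad \int_V T\,d\mu\leq\int_V\tau\,d\mu\leq(2/r)^d .
\end{equation}
Let $V^*$ be the set of points of $V$ whose large and small cells are full, and which lie in the $1/K$-core of both. Then $\mu(V\setminus V^*)\leq C/K$.

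\begin{lemma}\label{lem:times}
Assume~\eqref{H}. For every choice of the parameters,
\[
\mu\bigl\{x\in V:\ T(x)<\tau(x_{m(x)})\bigr\}\geq\frac{1}{C\log^2K} .
\]
\end{lemma}

\begin{proof}
Write $F(x)=x_{T(x)}$. Suppose that $x\in V^*$ and $\tau(x)=T(x)<\infty$. Then $|F(x)-x|_\infty\leq r$. Take the move $h$ which sends $F(x)$ to $x$, in the cube of side $R/K$ centred at $x$. It has size at most $CK^{-1/2}$. Its cube lies in the large cell of $x$, which $x_1,\ldots,x_{T(x)-1}$ avoid. So $x$ is periodic for $h\circ g$, contrary to~\eqref{H'}. Therefore, almost everywhere on $V^*$,
\[
\tau\geq T+T\circ F\geq2\sqrt{T\cdot(T\circ F)} .
\]
By~\eqref{eq:kac} and Jensen's inequality, $\log T$ and $\log\tau$ have norm at most $C\log K$ in $L^2(V)$. Since $F$ preserves $\mu|_V$, we obtain
\begin{align*}
\int_V\log\tau\,d\mu
&\geq\mu(V^*)\log2+\int_V\log T\,d\mu-CK^{-1/2}\log K\\
&\geq\tfrac12\mu(V)+\int_V\log T\,d\mu .
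\end{align*}
Let $E$ be the set in the statement. Since $x\mapsto x_{m(x)}$ preserves $\mu|_V$,
\[
\tfrac12\mu(V)\leq\int_V\log\frac{\tau(x_{m(x)})}{T(x)}\,d\mu\leq\int_E\log\tau(x_{m(x)})\,d\mu\leq C\mu(E)^{1/2}\log K .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
Assume~\eqref{H}.

\step{Setup}
Write $m=m(x)$ and $T=T(x)$. Let $\mathcal{G}$ be the event that both of the following hold.
\begin{itemize}
\item[(i)] We have $m\leq N$ and $x_m\in V^*$. The sequence $(x_0,\ldots,x_m)$ is fresh and has a $v$-bridge for every $v\in\mathcal{N}$.
\item[(ii)] We have $x_T\in V^*$ and $T<\tau(x_m)$.
\end{itemize}
By~\eqref{eq:kac}, the set where $m>N$ has measure at most $1/K$. By invariance of $\mu|_V$, the sets where $x_m\notin V^*$ or $x_T\notin V^*$ have measure at most $C/K$. So Proposition~\ref{prop:bridges} and Lemma~\ref{lem:times} give
\begin{equation}\label{eq:lower}
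\mathbf{P}(\mathcal{G})\geq\frac{1}{C\log^2K}-\frac CK .
\end{equation}
We will show that $\mathbf{P}(\mathcal{G})\leq C/K$, which is a contradiction for large $K$.

Fix $x$, the offsets, a full small cell $c\subset V$, and all the remaining parameters except $\theta_c$. Let $\mathcal{H}_c$ be the event that (i) holds and $x_m\in c$. Suppose that $\mathcal{H}_c$ holds for one value of $\theta_c$. By freshness, neither the orbit nor any of its bridges enters $c$ before time $m$. Changing $\theta_c$ changes $\phi$ and $g$ only on $c$. So $\mathcal{H}_c$ holds for every value of $\theta_c$, with the same $m$, the same points $x_0,\ldots,x_m$ and the same bridges.

Assume that this is the case. For each $v\in\mathcal{N}$ choose a $v$-bridge $(z^v_t)$, independently of $\theta_c$. Let $Z$ be the union of the closed cubes $P^v_t$ of side $K\sigma$ centred at the points $z^v_t$, for $v\in\mathcal{N}$ and $1\leq t\leq n$.

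\step{The orbit avoids the bridges}
Let $G$ denote the map $g$ with $\theta_c=0$, and let $\tau_G$ be its first return time to $c$. As $x_m\in c^{1/K}$, the point $y=\phi(x_m)=x_m+\theta_c$ is uniformly distributed in a cube of side $2\rho$ inside $c$. Since $g=G$ outside $c$, we have $\tau(x_m)=\tau_G(y)$ and
\[
x_{m+j}=G^j(y)\qquad\text{for }1\leq j\leq\tau_G(y) .
\]
As $G$ is injective, the sets $G^j\{y\in c:\tau_G(y)\geq j\}$, $j\geq1$, are pairwise disjoint. As $G$ preserves $\mu$, the points $y\in c$ with $G^j(y)\in Z$ for some $1\leq j\leq\tau_G(y)$ therefore have measure at most $\mu(Z)$. Thus the condition
\begin{equation}\label{eq:avoid}
x_{m+j}\notin Z\qquad\text{for }1\leq j\leq\tau(x_m)
\end{equation}
fails with probability, in $\theta_c$, at most
\begin{equation}\label{eq:volume}
\frac{\mu(Z)}{(2\rho)^d}\leq CK^{2d}\,n\Bigl(\frac{K\sigma}{\rho}\Bigr)^d=CK^{2d}\,K^{32d-1}\,K^{-34d}=\frac CK .
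\end{equation}

\step{Construction of the perturbation}
Suppose that both (ii) and~\eqref{eq:avoid} hold. Let $Q$ be the large cell of $x$. Freshness gives $T>m$. Choose $v\in\mathcal{N}$ with $|x+v-x_T|_\infty\leq r$, and write $z_t=z^v_t$ and $P_t=P^v_t$. Let $P_0$ be the cube of side $R/K$ centred at $x_T$. Since $x_T\in V^*$, it lies in $Q$.

Let $h$ consist of the move in $P_0$ sending $x_T$ to $z_0=x+v$ and, for $1\leq t\leq n$, the move in $P_t$ sending $g(z_{t-1})$ to $z_t$. For $0\leq t\leq n$ the cube $P_t$ lies in the block of $z_t$. These blocks are active and distinct, so $h$ is a layer.

We check that $h$ fixes $x_t$ for $n<t<T$. If $t\leq m$, then $x_t=z_t$ lies in none of these blocks, because the bridge is fresh. If $m<t<T$, then $x_t\notin Q$ by the definition of $T$. Also $x_t\notin Z$ by~\eqref{eq:avoid}, since $t-m<T<\tau(x_m)$. Hence
\[
z_0,\ z_1,\ \ldots,\ z_n=x_n,\ x_{n+1},\ \ldots,\ x_{T-1}
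\]
is a periodic orbit of $h\circ g$, and $z_0\in V$.

\step{Size of the perturbation}
By~\eqref{eq:bridge} and the choice of $v$, the displacement in each move of $h$ is at most $C/K$ times the side of its cube. By~\eqref{eq:size} and~\eqref{eq:alpha}, $h$ has size at most $CK^{-1/2}\leq\gamma$. This contradicts~\eqref{H'}.

So on $\mathcal{H}_c$ condition (ii) forces~\eqref{eq:avoid} to fail. By~\eqref{eq:volume} and Fubini's theorem, $\mathbf{P}(\mathcal{G}\cap\mathcal{H}_c)\leq(C/K)\,\mathbf{P}(\mathcal{H}_c)$, conditionally on the offsets. The events $\mathcal{H}_c$ are disjoint and cover $\mathcal{G}$. Summing over $c$ gives $\mathbf{P}(\mathcal{G})\leq C/K$, contrary to~\eqref{eq:lower}. Hence~\eqref{H} is false.
\end{proof}

\section{Part II -- Diffeomorphisms and Flows}

\subsection{Preliminaries.}\label{sec:prelim2}
By the theorems of Moser and Darboux, a volume form or a symplectic form is standard in suitable local coordinates. Suppose we are given finitely many such charts, each defined near a closed round ball. After a common rescaling and suitable translations, the balls are pairwise disjoint subsets of $\T$. The form is then the same constant multiple of the standard one in each of them. In the symplectic, Hamiltonian and Reeb cases we use Hamiltonian moves.

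A periodic orbit is {\it non-degenerate\/} if the derivative $P$ of its return map does not have $1$ as an eigenvalue. Such an orbit persists under $C^1$-small changes of the return map. The orbit in Theorem~\ref{thm:model} can be made non-degenerate in the usual way. Indeed, $S\mapsto\det(I-SP)$ is a non-zero analytic function on the connected group $\mathrm{SL}(d,\mathbb{R})$, respectively $\mathrm{Sp}(d,\mathbb{R})$. So it is non-zero at the time-one map of some arbitrarily small linear vector field. Cutting off a potential for this field in a small cube about one point of the orbit gives the required perturbation, which is as $C^\infty$-small as we wish.

Thus, by Lemma~\ref{lem:move}, Theorem~\ref{thm:model} provides smooth vector fields $W_1,\ldots,W_4$ with the following properties. They are divergence-free or Hamiltonian, they are supported in cubes disjoint from $\Sigma$, and they are arbitrarily $C^{1+\alpha}$-small. In the Hamiltonian case their Hamiltonians are supported in the same cubes and are $C^{2+\alpha}$-small. Finally, composing $f$ successively with their time-one maps creates a non-degenerate periodic orbit through $U$.

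\subsection{The Closing Lemma and genericity for diffeomorphisms.}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Cover $M$ by the interiors of closed balls $S_1,\ldots,S_q$, with charts $\iota_i\colon S_i\to\T$ as above. Let $E=\bigcup_i\partial S_i$ and $E'=E\cup f^{-1}(E)$. Define $\iota\colon M\setminus E\to\T$ by $\iota(x)=\iota_i(x)$, where $i$ is the least index with $x\in S_i$. Set
\[
\Sigma=\bigcup_i\iota_i(S_i\cap E'),\qquad O=\iota(M\setminus E') .
\]
The compact set $\Sigma$ lies in finitely many compact pieces of $C^2$-hypersurfaces, and $O$ is a union of components of $\T\setminus\Sigma$. Let $\hat f$ equal $\iota\circ f\circ\iota^{-1}$ on $O$, and the identity on the other components. Then $\hat f$ is admissible.

Apply Section~\ref{sec:prelim2} to $\hat f$ and $\iota(U\setminus E')$. The periodic orbit obtained lies in $O$. Each supporting cube is either contained in $O$ or disjoint from it. Discard the cubes of the second kind, and pull the vector fields back to $M$ by $\iota$. The composition $h$ of their time-one maps has the required properties, and the periodic orbit is non-degenerate.
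\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
(a) It suffices to approximate a $C^2$-diffeomorphism $f$. By Theorem~\ref{thm:A}, there are $h_j\to\mathrm{id}$ in $C^{1+\alpha}$ such that $h_j\circ f$ has a periodic point $y_j$, with $y_j\to x$. Using moves in a fixed cube about $x$, choose $\omega$-preserving maps $k_j\to\mathrm{id}$ in $C^\infty$ with $k_j(y_j)=x$. Then $x$ is periodic for $k_j\circ h_j\circ f\circ k_j^{-1}$, and these maps tend to $f$ in $C^{1+\alpha}$.

(b) For each non-empty open set $U$, the maps with a non-degenerate periodic point in $U$ form an open subset of $\mathcal{D}^{1+\alpha}_\omega(M)$. By the preceding proof of Theorem~\ref{thm:A}, this subset is dense. Now intersect over a countable basis of $M$.
\end{proof}

\subsection{The Closing Lemma and genericity for flows.}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Transversals to $X$ carry a form which is preserved by holonomy. It is a volume form in case (a) and a symplectic form in cases (b) and~(c).

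\step{Setup}
Choose pairwise disjoint closed transverse disks $S_1,\ldots,S_q$, each a round ball in standard coordinates, and a time $t_1>0$. We require that the interior of some disk meets $U$, and that every open orbit segment of duration $t_1$ meets the interior of some disk. (To achieve disjointness, start from any finite family. Cover each disk in turn by much smaller ones, and push these slightly along the flow, off those already chosen.) Identify $S=\bigcup_iS_i$ with a union of disjoint balls in $\T$.

Let $\Sigma$ be the set of points of $S$ whose orbit meets $\partial S$ at a time in $[0,t_1]$. It is compact and lies in finitely many compact pieces of hypersurfaces, namely images of parts of $\partial S$ under local holonomies. The first return map $f$ to $S$ is smooth and injective on $S\setminus\Sigma$. Its derivatives are bounded, since return times are bounded and transversality is uniform. Extended by the identity outside $S$, it is admissible. Take $W_1,\ldots,W_4$ as in Section~\ref{sec:prelim2}, for the open set $U\cap\operatorname{int}S$.

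\step{Construction of the perturbation}
Fix an embedded flow box $S\times[-t_0,0]$, with coordinates $(z,t)$ in which $X=\partial_t$. Fix smooth functions $\beta_1,\ldots,\beta_4$ of integral one, with consecutive disjoint supports in $(-t_0,0)$. Put $W^t=\sum_i\beta_i(t)W_i$. If $\partial_t$ is replaced by $\partial_t+W^t$ in the box, then the return map is composed with the four time-one maps. So there is a non-degenerate periodic orbit through $U$.

In case (a) the new field is divergence-free and $C^{1+\alpha}$-close to $X$, as required. In the other two cases, let $\omega_0$ be the symplectic form on $S$. Write $\omega_0(W^t,\cdot)=dJ^t$, where $(z,t)\mapsto J^t(z)$ is compactly supported in the interior of the box and $C^{2+\alpha}$-small.

In case (b), the Hamiltonian flow-box theorem extends $(z,t)$ to coordinates $(z,t,e)$ near the box, in which $H=e+\mathrm{const}$ and the symplectic form is $\omega_0+dt\wedge de$. Take $H'=H+\chi(e)J^t(z)$, where $\chi$ is a fixed cut-off function equal to one near zero. On the level of $H'$ with the original energy we have $e=-J^t(z)$ and $\chi(e)=1$. There the motion is given by $\dot t=1$ and $\dot z=W^t(z)$.

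In case (c) take $\lambda'=\lambda+J^t(z)\,dt$. This is a contact form, being $C^1$-close to $\lambda$. In the box, the kernel of $d\lambda'=\omega_0+dJ^t\wedge dt$ is spanned by $\partial_t+W^t$.

\step{Genericity}
By Sard's theorem, a smooth Morse function on $M$ has a regular level meeting any given non-empty open set. By (b), the Hamiltonians with a non-degenerate periodic orbit through that set are therefore dense in the $C^{2+\alpha}$-closure of $C^\infty(M)$. They also form an open set. We conclude as in the proof of Theorem~\ref{thm:B}(b).
\end{proof}

\section{Concluding Remarks and Open Problems.}\label{sec:open}

\begin{enumerate}
\item
Smooth maps are $C^1$-dense among symplectic~\cite{Zehnder} and among volume-preserving~\cite{Avila} $C^1$-diffeomorphisms. So Theorem~\ref{thm:A} gives a new proof of the Pugh--Robinson Theorem in dimension three or greater. For conservative maps, this is a proof by approximation from a H\"older Closing Lemma of the kind asked for in~\cite{FHT}, although the H\"older class lies above $C^1$ rather than below it.

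\item
What is the best exponent? In particular, does Theorem~\ref{thm:A} hold for some $\alpha>0$ independent of the dimension, or for every $\alpha<1$?

\item
The assumption $d\geq3$ reconciles Proposition~\ref{prop:bridges}, which needs $n\gg(R/\sigma)^2$, with the estimate~\eqref{eq:volume}, which needs $n\ll(R/\sigma)^d$. The method therefore stops exactly at surfaces, where Floer theory applies.

\item
Regularity of $f$ was used only in Section~\ref{sec:short}. Does Theorem~\ref{thm:B} hold in the space of all conservative $C^{1+\alpha}$-diffeomorphisms?

\item
Is there a $C^{1+\alpha}$-Closing Lemma for dissipative diffeomorphisms, or a $C^{1+\alpha}$-Connecting Lemma for conservative ones?
\end{enumerate}

\appendix

\section{Basic Moves}\label{app:moves}

\begin{lemma}\label{lem:move}
Let $Q$ be a cube of side $a<1$, let $0<\kappa\leq\frac14$ and let $|\theta|\leq\kappa a/2$. There is a smooth divergence-free vector field $W$, supported in the interior of $Q$, whose time-one map equals $x\mapsto x+\theta$ on $Q^\kappa$, and such that
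\[
\|W\|_{C^{1+\alpha}}\leq C\,\frac{|\theta|}{\kappa^2a}\,(\kappa a)^{-\alpha} .
\]
Here $C$ depends only on $d$. If $d$ is even, $W$ can be taken Hamiltonian, with a Hamiltonian supported in the interior of $Q$ whose $C^{2+\alpha}$-norm obeys the same bound. For a sum of such fields, or Hamiltonians, in cubes with disjoint interiors, the norm is at most $C$ times the largest of these bounds.
\end{lemma}

\begin{proof}
Put the origin at the centre of $Q$. Take a smooth function $\chi$, depending only on $a$ and $\kappa$, which is supported in the interior of $Q$, equals one near $Q^{\kappa/2}$, and satisfies $\|D^k\chi\|\leq C(\kappa a)^{-k}$ for $k\leq3$. In the volume-preserving case let
\[
J_{ij}(x)=\chi(x)\,\frac{\theta_ix_j-\theta_jx_i}{d-1},\qquad W=\sum_{i,j}(\partial_jJ_{ij})\,\partial_i .
\]
This field is divergence-free because $J_{ij}$ is antisymmetric. In the symplectic case let $W$ be the Hamiltonian vector field of $J(x)=\chi(x)\,\omega_0(\theta,x)$, where $\omega_0$ is the standard form. In both cases $W=\theta$ on $Q^{\kappa/2}$, and trajectories starting in $Q^\kappa$ stay there up to time one.

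We have $\|D^kJ\|\leq C|\theta|\,a\,(\kappa a)^{-k}$ for $k\leq3$. Interpolating between $k=2$ and $k=3$ gives the stated bounds. For the last claim, join two points by a segment, and compare each of them with the point where the segment leaves its cube. There the field and its derivatives vanish.
\end{proof}

The moves of Section~\ref{sec:prelim} are the time-one maps of these fields. By Gr\"onwall's inequality, the time-one map of a $C^{1+\alpha}$-small vector field is $C^{1+\alpha}$-close to the identity.

\begin{thebibliography}{99}

\bibitem{AZ}
D.V.~Anosov and E.V.~Zhuzhoma.
\emph{Closing lemmas}.
Differential Equations \textbf{48} (2012), 1653--1699.

\bibitem{AI}
M.~Asaoka and K.~Irie.
\emph{A $C^\infty$ closing lemma for Hamiltonian diffeomorphisms of closed surfaces}.
Geom. Funct. Anal. \textbf{26} (2016), 1245--1254.

\bibitem{Avila}
A.~Avila.
\emph{On the regularization of conservative maps}.
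Acta Math. \textbf{205} (2010), 5--18.

\bibitem{BDKY}
I.~Benjamini, H.~Duminil-Copin, G.~Kozma and A.~Yadin.
\emph{Disorder, entropy and harmonic functions}.
Ann. Probab. \textbf{43} (2015), 2332--2373.

\bibitem{CS}
E.~\c{C}ineli and S.~Seyfaddini.
\emph{The strong closing lemma and Hamiltonian pseudo-rotations}.
arXiv:2210.00771.

\bibitem{CST}
E.~\c{C}ineli, S.~Seyfaddini and S.~Tanny.
\emph{Ergodic closing lemmas and invariant Lagrangians}.
arXiv:2502.11566.

\bibitem{CPZ}
D.~Cristofaro-Gardiner, R.~Prasad and B.~Zhang.
\emph{Periodic Floer homology and the smooth closing lemma for area-preserving surface diffeomorphisms}.
arXiv:2110.02925.

\bibitem{EH}
O.~Edtmair and M.~Hutchings.
\emph{PFH spectral invariants and $C^\infty$ closing lemmas}.
arXiv:2110.02463.

\bibitem{FHT}
E.~de~Faria, P.~Hazard and C.~Tresser.
\emph{Genericity of infinite entropy for maps with low regularity}.
arXiv:1709.02431.

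\bibitem{GS}
S.~Gan and Y.~Shi.
\emph{$C^r$-closing lemma for partially hyperbolic diffeomorphisms with 1D-center bundle}.
arXiv:2004.06855.

\bibitem{Herman}
M.~Herman.
\emph{Exemples de flots hamiltoniens dont aucune perturbation en topologie $C^\infty$ n'a d'orbites p\'eriodiques sur un ouvert de surfaces d'\'energies}.
C. R. Acad. Sci. Paris \textbf{312} (1991), 989--994.

\bibitem{Irie}
K.~Irie.
\emph{Dense existence of periodic Reeb orbits and ECH spectral invariants}.
J. Mod. Dyn. \textbf{9} (2015), 357--363.

\bibitem{IrieSurvey}
K.~Irie.
\emph{Strong closing lemmas in Hamiltonian dynamics}.
arXiv:2512.05523.

\bibitem{Kac}
M.~Kac.
\emph{On the notion of recurrence in discrete stochastic processes}.
Bull. Amer. Math. Soc. \textbf{53} (1947), 1002--1010.

\bibitem{KV}
V.A.~Kaimanovich and A.M.~Vershik.
\emph{Random walks on discrete groups: boundary and entropy}.
Ann. Probab. \textbf{11} (1983), 457--490.

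\bibitem{Mane}
R.~Ma\~n\'e.
\emph{An ergodic closing lemma}.
Ann. of Math. \textbf{116} (1982), 503--540.

\bibitem{Poincare}
H.~Poincar\'e.
\emph{Les m\'ethodes nouvelles de la m\'ecanique c\'eleste, Tome I}.
Gauthier-Villars, 1892.

\bibitem{Pugh}
C.C.~Pugh.
\emph{The closing lemma}.
Amer. J. Math. \textbf{89} (1967), 956--1009.

\bibitem{PR}
C.C.~Pugh and C.~Robinson.
\emph{The $C^1$ closing lemma, including Hamiltonians}.
Ergodic Theory Dynam. Systems \textbf{3} (1983), 261--313.

\bibitem{Smale}
S.~Smale.
\emph{Mathematical problems for the next century}.
Math. Intelligencer \textbf{20} (1998), no.~2, 7--15.

\bibitem{XZ}
Z.~Xia and H.~Zhang.
\emph{A $C^r$ closing lemma for a class of symplectic diffeomorphisms}.
arXiv:math/0503225.

\bibitem{Xue}
J.~Xue.
\emph{Closing lemma and KAM normal form}.
arXiv:2207.06208.

\bibitem{Zehnder}
E.~Zehnder.
\emph{Note on smoothing symplectic and volume-preserving diffeomorphisms}.
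Geometry and Topology, Lecture Notes in Mathematics 597, Springer-Verlag, 1977, 828--854.

\end{thebibliography}
\end{document}
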